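\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem*{defn*}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathsf X}
\newcommand{\E}{\mathsf E}
\newcommand{\V}{\mathsf V}
\newcommand{\W}{\mathsf W}
\newcommand{\LL}{\mathsf L}
\newcommand{\Aff}{\mathsf{Aff}}
\newcommand{\Isom}{\mathsf{Isom}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\PO}{\mathsf{PO}}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Det}{\mathsf{Det}}
\newcommand{\tr}{\mathsf{tr}}
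\newcommand{\bG}{\overline{\Gamma}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Complete affine manifolds]{Complete affine manifolds in dimensions four and five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete affine $3$-manifold whose fundamental group is not virtually solvable is a Margulis spacetime. We give the corresponding classification in dimension four: every such manifold is an affine line bundle over a Margulis spacetime, or is Seifert fibered by circles over an orbifold quotient of Minkowski $3$-space. It follows that a complete affine $4$-manifold with finitely generated fundamental group is finitely covered by the interior of a compact manifold. In dimension five we show that the fundamental group is an extension of a Fuchsian group by a virtually polycyclic group. Hence it is finitely presented whenever it is finitely generated, and five is the largest dimension in which this holds.
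\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{complete affine manifold} is a quotient $M=\X/\Gamma$ of a real affine space $\X$ by a group $\Gamma$ of affine transformations acting freely and properly. Milnor~\cite{Milnor} asked which groups $\Gamma$ occur. If $\Gamma$ is virtually solvable, then it is virtually polycyclic and is cocompact in a virtually solvable Lie group acting properly on $\X$. This paper concerns the remaining manifolds. We classify them in dimension four, and describe their fundamental groups in dimension five.

The model is the theory in dimension three. By Fried--Goldman~\cite{FG} and Mess~\cite{Mess}, a complete affine $3$-manifold with non-virtually solvable fundamental group is flat Lorentzian, and its fundamental group is free. Such manifolds are called \emph{Margulis spacetimes}, after the first examples~\cite{Margulis}. Charette, Drumm and Goldman~\cite{CDG} classified those associated to a one-holed torus, and Danciger, Gu\'eritaud and Kassel~\cite{DGKarc} those associated to any convex cocompact surface. A Margulis spacetime with finitely generated fundamental group is the interior of a handlebody \cite{ChoiGoldman,DGKtame,ChoiDG}. See \cite{DDGS} for a survey.

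Our main result is that dimension four reduces completely to dimension three. Let $\E$ denote Minkowski $3$-space.

\begin{mainthm}\label{thm:four}
Let $M=\X/\Gamma$ be a complete affine $4$-manifold, and suppose that $\Gamma$ is not virtually solvable. Then $\Gamma$ preserves a foliation of $\X$ by parallel lines whose leaf space identifies with $\E$, and $\Gamma$ acts on $\E$ by isometries. Its image $\bG\subset\Isom(\E)$ acts properly on $\E$. Furthermore, one of the following holds.
\begin{enumerate}
\item The map $\Gamma\to\bG$ is injective, and $M$ is an affine line bundle over the Margulis spacetime $\E/\bG$.
\item The kernel of $\Gamma\to\bG$ is generated by one translation along the leaves, and $M$ is Seifert fibered by circles over the orbifold $\E/\bG$.
\end{enumerate}
\end{mainthm}

Finite generation is not assumed. Conversely, any lift of a proper action on $\E$, with kernel as in (1) or (2), is proper (\S\ref{sec:conclusionfour}). Thus no properness conditions arise in dimension four beyond those of dimension three. For example, the convex bodies of \cite{CDG} also describe the line bundles in (1) associated to a one-holed torus, the remaining parameters being unconstrained.

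\begin{maincor}\label{cor:tame}
A complete affine $4$-manifold with finitely generated fundamental group $\Gamma$ has a finite cover diffeomorphic to the interior of a compact manifold. If $\Gamma$ is not virtually solvable, the cover may be taken to be $\mathcal H\times\R$ or $\mathcal H\times S^1$, where $\mathcal H$ is an open $3$-dimensional handlebody.
\end{maincor}

In dimension five there is still an associated hyperbolic surface.

\begin{mainthm}\label{thm:five}
Let $\X/\Gamma$ be a complete affine manifold of dimension at most five, and suppose that $\Gamma$ is not virtually solvable. Then the linear holonomy has a $3$-dimensional composition factor on which it preserves a Lorentzian inner product up to scale. The resulting homomorphism
\[
\Gamma\longrightarrow \PO(2,1)\cong\Isom(\mathsf H^2)
\]
has discrete image and virtually polycyclic kernel.
\end{mainthm}

\begin{maincor}\label{cor:fp}
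If $n\le 5$, a complete affine $n$-manifold with finitely generated fundamental group has finitely presented fundamental group. This fails for every $n\ge 6$.
\end{maincor}

The closest earlier work is that of Abels, Margulis and Soifer \cite{AMS02,AMS11,AMS20}. In proving the Auslander conjecture in dimensions at most six, they exclude many semisimple groups from the Zariski closure of the linear holonomy; see also Smilga~\cite{Smilga}. Section~\ref{sec:holonomy} follows their method. That method does not describe the actions whose Zariski closure involves $\SO(2,1)$, and these are our subject. For flat Lorentzian manifolds, a fibration with Euclidean fibers over a $3$-manifold is stated in Goldman--Labourie~\cite{GL}. Theorem~\ref{thm:four} assumes no invariant metric, and its fibers may be dilated and sheared. In the opposite direction, every right-angled Coxeter group acts properly on an affine space of large enough dimension~\cite{DGKcox}.

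The main new step is Proposition~\ref{prop:descent}. A proper action on a line bundle over $\E$ has no evident reason to be proper on $\E$: an element fixing a point of $\E$ may translate the fiber over that point. Given a sequence $a_n$ which violates properness on $\E$, we show that for a suitable fixed $h$ the conjugates $a_n^{-1}ha_n$ violate properness on $\X$. The translations of the fibers by $a_n$ and $a_n^{-1}$ cancel. What remains is a shear of uncontrolled size, and we use the shear itself to move a point back into a compact set. The second new step, Proposition~\ref{prop:dense}, excludes groups which are discrete in $\SO(2,1)\times\SL(2,\R)$ but dense in the first factor.

Theorem~\ref{thm:five} does not say which Fuchsian groups occur, and we do not decide whether Corollary~\ref{cor:tame} has an analog in dimension five.

Sections \ref{sec:notation} and \ref{sec:lorentz} fix notation and collect the results we quote. Section~\ref{sec:holonomy} restricts the linear holonomy, and Section~\ref{sec:fuchsian} proves Theorem~\ref{thm:five}. Section~\ref{sec:bundles} proves Theorem~\ref{thm:four}. The corollaries are deduced in Section~\ref{sec:tame}.

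\section{Notation and terminology}\label{sec:notation}

\subsection{Affine actions}
Denote by $\V$ the vector space underlying $\X$, and by $\LL:\Aff(\X)\to\GL(\V)$ the linear part. For a subspace $\V'\subset\V$, the affine subspaces parallel to $\V'$ form an affine space $\X/\V'$.

\begin{defn*}
A sequence $\gamma_n\in\Aff(\X)$ \emph{returns} if there is a bounded sequence $x_n\in\X$ such that $\gamma_nx_n$ is bounded.
\end{defn*}

A subgroup of $\Aff(\X)$ acts properly if and only if each returning sequence in it takes only finitely many values. In that case it is discrete. If $\gamma_n$ returns, then so does $\gamma_n^{-1}$.

\subsection{Linear groups}\label{sec:linear}
We use the following standard facts.
\begin{itemize}
\item A real linear group with no nonabelian free subgroup is virtually solvable \cite{Tits}. If it is also discrete, it is virtually polycyclic (see \cite{Milnor}).
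\item Let $\Gamma$ be a discrete subgroup of a Lie group $G$, and let $R$ be a closed connected solvable normal subgroup of $G$. Then the closure of the image of $\Gamma$ in $G/R$ has solvable identity component. This is a theorem of Auslander \cite[Theorem~8.24]{Raghunathan}.
\item In a Zariski dense subgroup of a connected semisimple real algebraic group, the loxodromic elements are Zariski dense \cite{Prasad}. Here an element is \emph{loxodromic} if its hyperbolic part is conjugate into an open Weyl chamber. Such elements are semisimple.
\item A Zariski dense subgroup of a connected simple Lie group is discrete or dense. If it is discrete, then so is its normalizer.
\end{itemize}

\section{Lorentzian geometry}\label{sec:lorentz}

The vector space underlying $\E$ is $\R^{2,1}$, with inner product $u\cdot w$. The identity component of $\SO(2,1)$ is $\SO(2,1)^0$.

\subsection{Null planes}
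If $\nu$ is a nonzero null vector, then $\nu^\perp/\R\nu$ is a Euclidean line. The next lemma expresses the fact underlying the identity $\alpha(\gamma^{-1})=\alpha(\gamma)$ for the Margulis invariant.

\begin{lemma}\label{lem:sign}
Let $\nu$ be null and let $A\in\SO(2,1)^0$ satisfy $A\nu\notin\R\nu$. If $w\ne0$ and both $w$ and $Aw$ lie in $\nu^\perp$, then $w\notin\R\nu$ and
\[
Aw\equiv -w \pmod{\R\nu}.
\]
\end{lemma}

\begin{proof}
Take $\nu$ to be future-pointing and put $\nu'=A^{-1}\nu$. Since $w$ is orthogonal to $\nu$ and $\nu'$, it is spacelike. Let $\sigma(\nu,w)$ be the sign of $\Det(\nu,w,\tau)$, where $\tau$ is future-pointing timelike. This sign is independent of $\tau$, is invariant under $\SO(2,1)^0$, and orients $\nu^\perp/\R\nu$. Taking $\tau=\nu+\nu'$ gives $\sigma(\nu',w)=-\sigma(\nu,w)$. Hence $\sigma(\nu,Aw)=-\sigma(\nu,w)$. Since $w$ and $Aw$ have the same length, the lemma follows.
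\end{proof}

\subsection{Margulis spacetimes}

\begin{thm}\label{thm:three}
Suppose that $F\subset\Isom(\E)$ acts freely and properly and is not virtually solvable.
\begin{enumerate}
\item $F$ is a free group \textup{\cite{FG,Mess}}.
\item If $F$ is finitely generated and $\LL(F)\subset\SO(2,1)^0$, then $\E/F$ is diffeomorphic to the interior of a compact handlebody.
\end{enumerate}
\end{thm}

Part (2) is proved in \cite{ChoiGoldman,DGKtame} when $F$ has no parabolic elements, and in \cite[Theorem~1.1]{ChoiDG} when it does.

\section{The linear holonomy}\label{sec:holonomy}

From now until \S\ref{sec:tame}, the group $\Gamma$ acts freely and properly on $\X$ and is not virtually solvable.

\subsection{The perfect core}
Let $G$ be the Zariski closure of $\LL(\Gamma)$, let $G^0$ be its Zariski identity component, and put $\Gamma^0=\Gamma\cap\LL^{-1}(G^0)$. The derived series of $G^0$ stabilizes at a connected perfect group $H$, which is normal in $G$. Write
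\[
H=S\ltimes U,
\]
with $S$ semisimple and $U$ unipotent. Choose a term $\Delta_0$ of the derived series of $\Gamma^0$ whose linear part is Zariski dense in $H$, and put $\Delta=[\Delta_0,\Delta_0]$. Then $\LL(\Delta)$ is Zariski dense in $H$, the subgroup $\Delta$ is normal in $\Gamma$, and $\Gamma/\Delta$ is virtually solvable.

Unless stated otherwise, \emph{submodules} and \emph{composition factors} of $\V$ refer to $H$. The group $U$ acts trivially on each composition factor, so the factors are the irreducible summands of $\V$ as an $S$-module. \emph{Weights} refer to a maximal torus in the complexification of $S$.

\begin{lemma}\label{lem:core}
\leavevmode
\begin{enumerate}
\item $S$ is not compact.
\item Every element of $G$ has $1$ as an eigenvalue. In particular zero is a weight of $\V$.
\item If $S$ acts trivially on a subquotient of $\V$, then so does $H$. If this subquotient is $\V/\V'$, then $\Delta$ acts trivially on $\X/\V'$.
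\item The homomorphism $\Delta\to S$ has discrete image and solvable kernel.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise $G\ltimes\V$ is amenable. Its discrete subgroup $\Gamma$ then contains no nonabelian free group, so is virtually solvable.

(2) An affine map whose linear part does not have $1$ as an eigenvalue has a fixed point. Thus $\det(g-1)$ vanishes on $\LL(\Gamma)$, and hence on $G$.

(3) The image of $H$ is both unipotent and perfect, so is trivial. For the second statement, $\Delta_0$ acts on $\X/\V'$ by translations.

(4) The kernel lies in $U\ltimes\V$. By Auslander's theorem, the closure of the image has solvable identity component. Its Lie algebra is normalized by a Zariski dense subgroup of $S$, so is zero.
\end{proof}

\subsection{Conjugates by large powers}
For $g\in\Aff(\X)$, let $\V^{>}$, $\V^c$ and $\V^{<}$ be the sums of the generalized eigenspaces of $\LL(g)$ for eigenvalues of modulus $>1$, $=1$ and $<1$, respectively. Put $\V^{\ge}=\V^>\oplus\V^c$. Suppose that $\LL(g)$ is semisimple on $\V^c$. Then we may choose an origin so that
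\begin{equation}\label{eq:normalform}
g(x)=\LL(g)x+v,\qquad \LL(g)v=v.
\end{equation}
The following is a form of an argument of Fried--Goldman \cite{FG} and Abels--Margulis--Soifer \cite[Propositions 2.9 and 2.10]{AMS20}.

\begin{lemma}\label{lem:conjugates}
Let $g$ be as in \eqref{eq:normalform}, with $\LL(g)$ semisimple on $\V^c$ and $\V^\ge\ne\V$. Suppose that $h\in\Aff(\X)$ satisfies
\begin{enumerate}
\item $\V^\ge+\LL(h)\V^\ge=\V$;
\item for some vector $w$, both $w$ and $\LL(h)w$ lie in $v+\V^>$.
\end{enumerate}
Then $\langle g,h\rangle$ does not act properly.
\end{lemma}

\begin{proof}
By (1), there is a point $x\in\V^\ge$ with $hx\in\V^\ge$. Put $x_n=g^{-n}(x+nw)$. Then
\begin{align*}
x_n&=\LL(g)^{-n}x+n\LL(g)^{-n}(w-v),\\
g^{-n}hg^n(x_n)&=\LL(g)^{-n}(hx)+n\LL(g)^{-n}\big(\LL(h)w-v\big).
\end{align*}
Both sequences are bounded as $n\to+\infty$, so $g^{-n}hg^n$ returns. If two of its terms were equal, then $h$ would commute with a positive power of $g$. Then $\LL(h)$ would preserve the proper subspace $\V^\ge$, contradicting (1).
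\end{proof}

\subsection{Zero weights}

\begin{prop}\label{prop:zeroweight}
If $\dim\V\le5$, then zero is a weight of some nontrivial composition factor of $\V$.
\end{prop}

\begin{proof}
Suppose not. If $\V$ has a nonzero trivial quotient $\V/\V'$, then by Lemma~\ref{lem:core}(3) the group $\Delta$ preserves an affine subspace parallel to $\V'$. It acts there freely and properly, with the same nontrivial composition factors. By induction on the dimension, we may therefore assume that $\V$ has no trivial quotient.

By Lemma~\ref{lem:core}(2) there is a trivial factor, so the nontrivial factors have total dimension at most four. Since $S$ is not compact, there are two cases.
\begin{itemize}
\item[(a)] There is exactly one nontrivial factor. It is $\Sym^3\R^2$ for $\SL(2,\R)$, or the standard module of one of
\begin{gather*}
\SL(2,\R),\quad\SL(3,\R),\quad\SL(4,\R),\quad\Sp(4,\R),\\
\SO(2,2),\quad\SO(3,1),\quad\SL(2,\C).
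\end{gather*}
\item[(b)] There are two nontrivial factors, both of dimension two, and one trivial factor. The group $S$ is $\SL(2,\R)$ or $\SL(2,\R)\times\SL(2,\R)$.
\end{itemize}

Choose $g\in\Delta$ whose image in $S$ is loxodromic and does not have $1$ as an eigenvalue on any nontrivial factor. The last condition is Zariski open, and is nonempty because these factors have no zero weight. In case (a) the trivial factors form a submodule, which $H$ fixes pointwise, so $\LL(g)$ is semisimple. In case (b) the space $\V^c$ is a line. Thus \eqref{eq:normalform} applies in both cases, and $\V^\ge\ne\V$.

For a nontrivial factor $\W$, let $\W^\ge\subset\W$ be the subspace induced by $\V^\ge$. We claim that $\W^\ge+s\W^\ge=\W$ for some $s\in S$. For $\SL(3,\R)$ and $\SL(4,\R)$, replace $g$ by $g^{-1}$ if necessary so that $2\dim\W^\ge\ge\dim\W$; the claim follows from transitivity on Grassmannians. For the other groups the restricted Weyl group contains $-1$, and we choose $s$ conjugating the hyperbolic part of $g$ to its inverse.

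The condition on $s$ is Zariski open, so some $h\in\Delta$ satisfies it on all nontrivial factors at once. The subspace $\V^\ge$ induces the whole of each trivial factor. Hence $\V^\ge+\LL(h)\V^\ge=\V$.

It remains to find $w$ as in Lemma~\ref{lem:conjugates}(2). If the trivial factors form a submodule, then $H$ fixes $v$ and we take $w=v$. Otherwise we are in case (b), with a composition series $\W_1\subset\V_2\subset\V$ in which $\V_2/\W_1$ is the trivial factor. The planes $\V^\ge\cap\V_2$ and $\LL(h)^{-1}\V^\ge\cap\V_2$ meet $\W_1$ in distinct lines. So their intersection is a line mapping onto $\V_2/\W_1$. Choose $w$ on it with $w\equiv v\pmod{\W_1}$. Then also $\LL(h)w\equiv v\pmod{\W_1}$. Both $w-v$ and $\LL(h)w-v$ lie in $\W_1\cap\V^\ge\subset\V^>$.

Lemma~\ref{lem:conjugates} now contradicts properness.
\end{proof}

\begin{prop}\label{prop:threedim}
If $\dim\V\le 5$, then $\V$ has a $3$-dimensional composition factor $\W$, on which $S$ acts as $S_1=\SO(2,1)$ or $S_1=\SO(3)$. Moreover, one of the following holds:
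\begin{enumerate}
\item $S_1=\SO(2,1)$ and $S\to S_1$ has finite kernel;
\item $\dim\V=5$ and $S=S_1\times\SL(2,\R)$, the other composition factor being $\R^2$.
\end{enumerate}
\end{prop}

\begin{proof}
A nontrivial irreducible real module of dimension at most five having zero as a weight is the standard module of $\SO(p,q)$ with $p+q\in\{3,5\}$, or the $5$-dimensional module of a real form of $\SL(2,\C)$.

Suppose that $\V$ is irreducible of dimension five. Then $H=S$ is $\SO(3,2)$, $\SO(4,1)$, or $\SL(2,\R)$ acting on $\Sym^4\R^2$. None of these is the Zariski closure of the linear part of a proper action. For the first two, see \cite[Theorem~A]{AMS02} and \cite[Theorem~A]{AMS11}. The third is covered by the Main Theorem of \cite{Smilga}, since the group is split of rank one and its Weyl group fixes the zero weight vector $x^2y^2$.

Thus Proposition~\ref{prop:zeroweight} gives a $3$-dimensional factor as stated. On the remaining dimensions $S$ acts trivially or as $\SL(2,\R)$. Since $S$ is not compact, (1) or (2) holds.
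\end{proof}

\section{The associated Fuchsian group}\label{sec:fuchsian}

Denote by $\rho_1:\Delta\to S_1$ the action on $\W$. Since $\Delta$ is a commutator subgroup, the image lies in the identity component $S_1^0$. In case (2) of Proposition~\ref{prop:threedim}, the group $\Delta$ has discrete image in a product, and we must show that its first projection is still discrete.

\subsection{Dense projections}

\begin{prop}\label{prop:dense}
In case \textup{(2)} of Proposition~\ref{prop:threedim}, the group $\rho_1(\Delta)$ is not dense in $S_1^0$.
\end{prop}

We assume density and construct an infinite word, one letter at a time, whose partial products keep a point bounded. Each letter is chosen to cancel the displacement accumulated so far. Cancellations of this kind go back to Margulis's Opposite Sign Lemma; compare \cite{AMS02,Smilga}.

\begin{proof}
Suppose that $\rho_1(\Delta)$ is dense, and let $\rho_2:\Delta\to\SL(2,\R)$ be the action on the other factor. For any neighborhood $\mathcal N$ of $1$ in $S_1^0$, the set $\rho_1^{-1}(\mathcal N)$ generates $\Delta$. Since $\rho_2(\Delta)$ preserves no line, we obtain:
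\begin{equation}\label{eq:move}
\parbox{0.8\textwidth}{for any lines $l,l'\subset\R^2$, some $t\in\Delta$ satisfies $\rho_1(t)\in\mathcal N$ and $\rho_2(t)l\ne l'$.}
\end{equation}

\smallskip\noindent\emph{Step 1: a screw motion.}
The nontrivial rotations form an open subset of $S_1^0$; for $\SO(2,1)$ we mean rotations about timelike axes. Choose $\gamma_j\in\Delta$ such that the $\rho_1(\gamma_j)$ are distinct and converge to such a rotation. By Lemma~\ref{lem:core}(4), $\rho_2(\gamma_j)\to\infty$. After passing to a subsequence, $\rho_2(\gamma_j)/\|\rho_2(\gamma_j)\|$ converges to a matrix $Z$ of rank one. By \eqref{eq:move}, there is $t$ with $\rho_1(t)$ as close to $1$ as we like and $\tr(\rho_2(t)Z)\ne0$. For large $j$, the element $g=t\gamma_j$ has $R:=\rho_1(g)$ a nontrivial rotation and $\rho_2(g)$ hyperbolic.

Write $\V=\R e^+\oplus\V^c\oplus\R e^-$, where $\LL(g)e^\pm=\lambda^{\pm1}e^\pm$ and $|\lambda|>1$. One of the two composition factors is a submodule. If it is $\W$, then $\V^c=\W$. Otherwise $\V^c$ projects isomorphically onto $\W$. Either way we identify $\V^c$ with $\W$.

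Choose the origin as in \eqref{eq:normalform}. Since $g$ has no fixed point, $v\ne0$, and $v$ spans the axis of $R$. Let $Q$ be the $S_1$-invariant quadratic form on $\W$, positive on $v^\perp$ and scaled so that $|Q(v)|=1$. Give $\W$ the Euclidean norm $|sv+y|^2=s^2+Q(y)$, where $y\in v^\perp$. This norm is $R$-invariant.

For signs $\eps,\eps'$, call $h\in\Delta$ \emph{$(\eps,\eps')$-transverse} if $\LL(h)e^\eps$ does not lie in the hyperplane
\[
\Pi_{\eps'}:=\V^c\oplus\R e^{-\eps'}.
\]
This says that $\rho_2(h)$ does not carry one given line to another. By \eqref{eq:move}, the $\rho_1$-images of the $(\eps,\eps')$-transverse elements are dense in $S_1^0$. For such an $h$ and $p\in\V^c$, the line $\LL(h)(p+\R e^\eps)$ meets $\Pi_{\eps'}$ in one point, and the $\V^c$-component of this point is $\rho_1(h)p$. Indeed, if $\W$ is a submodule, the point is $\LL(h)p$. Otherwise the $\V^c$-component is just the class in the quotient $\W$.

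\smallskip\noindent\emph{Step 2: a trapping region.}
There is a compact $R$-invariant set $K\subset\W$ containing $0$ such that, for every $p\in K$,
\begin{equation}\label{eq:trap}
Ap+\eps'v\in\operatorname{int}K\quad\text{for some $A\in S_1^0$ and some sign $\eps'$.}
\end{equation}
For $\SO(3)$, take $K=\{|p|\le2\}$ and rotate $p$ to $-|p|v$. For $\SO(2,1)$, take
\[
K=\{p:\ |p|\le3,\ |Q(p)|\le2\}.
\]
If $p\in K$ is timelike, move it to $sv$ with $|s|\le\sqrt2$, and choose $\eps'$ with $|s+\eps'|\le1$. If $p$ is spacelike, move it into $v^\perp$; then $|Ap+v|^2\le3$ and $|Q(Ap+v)|\le1$. If $p$ is null, move it close to $0$. This proves \eqref{eq:trap}.

By density and compactness, there are a finite set $\mathcal F\subset\Delta$ and $\delta>0$ with the following property. For each sign $\eps$ and each $p\in K$, there are a sign $\eps'$ and an $(\eps,\eps')$-transverse $h\in\mathcal F$ such that
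\begin{equation}\label{eq:margin}
\text{the $\delta$-ball about $\rho_1(h)p+\eps'v$ lies in $K$.}
\end{equation}

\smallskip\noindent\emph{Step 3: strands.}
Fix a large constant $C$, and then a large integer $n$. A \emph{strand of type $\eps$} is a parametrized segment
\[
t\longmapsto np+be^{-\eps}+t(e^\eps+u),\qquad |t|\le Cn,
\]
where $p\in K$, $|b|\le1$, and $u\in\Pi_\eps$ has norm at most $n^{-2}$. All strands lie in one bounded set.

Given a strand $\sigma$, choose $h$ and $\eps'$ as in \eqref{eq:margin}. We claim that $g^{\eps'n}h(\sigma)$ contains a strand of type $\eps'$, and that the parameter is stretched by a factor of at least $2$. In what follows, implied constants are independent of $n$ and $\sigma$.

The segment $h(\sigma)$ is $t\mapsto\LL(h)(np+te^\eps)+O(1)$. If $C$ is large in terms of $\mathcal F$ and $K$, it crosses $\Pi_{\eps'}$ at a parameter $t_0$ with $|t_0|\le Cn/2$. By Step~1, the crossing point has $\V^c$-component $n\rho_1(h)p+O(1)$. Its $e^{-\eps'}$-component is $O(n)$.

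Now apply $g^{\eps'n}$. Since $Rv=v$, the image of the crossing point is $np'+b'e^{-\eps'}$, where
\[
p'=R^{\eps'n}\big(\rho_1(h)p+\eps'v+O(1/n)\big),\qquad b'=O(n|\lambda|^{-n}).
\]
For large $n$, we have $p'\in K$ by \eqref{eq:margin}, and $|b'|\le1$. The direction vector $e^\eps+u$ is carried to $\kappa\lambda^n(e^{\eps'}+u')$. Here $|\kappa|$ is bounded below by transversality, and $u'\in\Pi_{\eps'}$ is $O(|\lambda|^{-n})$. The new parameter is $t'=\kappa\lambda^n(t-t_0)$, and it covers $[-Cn,Cn]$. This proves the claim.

Iterating gives strands $\sigma_m$ and elements $a_m\in\Delta$ with $\sigma_m\subset a_m(\sigma_{m-1})$. Put $w_m=a_m\cdots a_1$. The compact sets $w_m^{-1}(\sigma_m)$ are nested, so they have a common point $x$. Then $w_mx$ is bounded, while $\|\LL(w_m)\|\to\infty$. Thus $w_m$ returns and takes infinitely many values, contradicting properness.
\end{proof}

\subsection{Discreteness}

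\begin{proof}[Conclusion of the proof of Theorem~\ref{thm:five}]
We first show that $S_1=\SO(2,1)$ and that $\rho_1$ has discrete image and virtually solvable kernel. In case (1) of Proposition~\ref{prop:threedim}, this follows from Lemma~\ref{lem:core}(4).

In case (2), the Zariski dense group $\rho_1(\Delta)$ is not dense, so it is discrete. Being infinite, it does not lie in $\SO(3)$. Suppose that $\ker\rho_1$ is not virtually solvable. It acts freely and properly on $\X$, and the only nontrivial composition factor for its own perfect core is $\R^2$. This contradicts Proposition~\ref{prop:zeroweight} applied to $\ker\rho_1$.

Since $H$ is normal in $G$, each composition factor of $\V$ for $G$ is a sum of irreducible $H$-modules of equal dimension. There is only one factor of dimension three for $H$, so $\W$ is also a composition factor for $G$. The action of $G$ on $\W$ normalizes $\SO(2,1)$, so it preserves the Lorentzian inner product up to scale.

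The image of $\Gamma$ in $\PO(2,1)$ normalizes the discrete Zariski dense group $\rho_1(\Delta)$, hence is discrete. Let $N$ be the kernel. Both $N\cap\Delta=\ker\rho_1$ and $N/(N\cap\Delta)$ are virtually solvable. So $N$ contains no nonabelian free group, and is virtually polycyclic by \S\ref{sec:linear}.
\end{proof}

\section{Affine line bundles over Minkowski space}\label{sec:bundles}

In this section $\dim\X=4$. By Proposition~\ref{prop:threedim}, $S=\SO(2,1)$, and the composition factors of $\V$ are $\W=\R^{2,1}$ and a trivial line.

\subsection{The invariant line}

\begin{lemma}\label{lem:line}
The vectors fixed by $H$ form a line $\ell\subset\V$.
\end{lemma}

\begin{proof}
The fixed subspace has dimension at most one. Suppose it is zero. Then $\W$ is a submodule, and $U$ is a nonzero $S$-submodule of $\Hom(\V/\W,\W)\cong\W$, hence all of it. So $A-1$ maps $\V$ onto $\W$ for some $A\in H$: take a hyperbolic element of $S$, and compose it with an element of $U$ which shears in the direction of its fixed vector.

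This condition is Zariski open in $H$, so it holds for $A=\LL(\gamma)$ with some $\gamma\in\Delta$. By Lemma~\ref{lem:core}(3), $\gamma$ acts trivially on $\X/\W$. Its translational part therefore lies in $\W=(A-1)\V$, and $\gamma$ has a fixed point. This is a contradiction.
\end{proof}

Since $H$ is normal in $G$, the line $\ell$ is $G$-invariant. The group $G$ acts on $\ell$ by a character $\theta$. It acts on $\V/\ell=\R^{2,1}$ by maps $cA$, where $c$ is a character and $A\in\SO(2,1)$.

\begin{lemma}\label{lem:isometric}
$|c|=1$ on $\Gamma$. Hence $\Gamma$ acts by isometries on $\E:=\X/\ell$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:core}(2), the function
\[
(\theta-1)(c-1)\big(c^2-(\tr A-1)c+1\big)
\]
vanishes on the irreducible variety $G^0$. The last factor does not vanish identically on $S$. So $\theta\equiv1$ or $c\equiv1$ on $G^0$.

Suppose that $|c|\not\equiv1$ on $\Gamma$. Then some $g_1\in\Gamma^0$ has $|c(g_1)|>1$, and $\Gamma^0$ fixes $\ell$ pointwise. By Zariski density, there is $g_2\in\Delta$ such that $A(g_2)$ is hyperbolic and $A(g_1)$ does not carry its attracting null line to its repelling one. For large $m$, the element $g=g_1g_2^m$ acts on $\V/\ell$ with eigenvalues $c\lambda$, $c$, $c/\lambda$, where $c=c(g_1)$ and $|\lambda|>|c|>1$.

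For this $g$ we have $\V^c=\ell$, and $\V^\ge/\ell$ is a null plane. Choose $h\in\Delta$ which moves this plane. Lemma~\ref{lem:conjugates} applies with $w=v\in\ell$, contradicting properness.
\end{proof}

Choose coordinates $\X=\E\times\R$. Each $\gamma\in\Gamma$ then has the form
\begin{equation}\label{eq:bundle}
\gamma(y,z)=\big(\bar\gamma y,\ \theta(\gamma)z+f_\gamma(y)\big),
\end{equation}
where $\bar\gamma\in\Isom(\E)$ and $f_\gamma$ is an affine function on $\E$. Let $\bG=\{\bar\gamma:\gamma\in\Gamma\}$.

\subsection{Descent of properness}

\begin{prop}\label{prop:descent}
The group $\bG$ acts properly on $\E$.
\end{prop}

\begin{proof}
Suppose not. After passing to a subgroup of finite index containing $\Delta$, we may assume that $\LL(\bG)\subset\SO(2,1)^0$.

\smallskip\noindent\emph{Step 1: a returning sequence.}
We claim that some sequence $a_n\in\Gamma$ is such that $\bar a_n$ returns and $\LL(\bar a_n)\to\infty$.

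Take a returning sequence of distinct elements of $\bG$. If the linear parts are unbounded, pass to a subsequence. Otherwise two of them coincide, since $\LL(\bG)$ is discrete by Theorem~\ref{thm:five}. Then $\bG$ contains a nontrivial translation. By irreducibility, its translations span $\R^{2,1}$. Choose $\bar g\in\bG$ with hyperbolic linear part, and translations $\tau_n\in\bG$ such that $\tau_n\bar g^n$ moves the origin a bounded distance. Lifts of these elements prove the claim.

\smallskip\noindent\emph{Step 2: the graph of $a_n$.}
Pass to a subsequence along which there are convergent points $y_n$ and $y_n'=\bar a_ny_n$. By the Cartan decomposition, we may also assume that
\[
\LL(\bar a_n)\,e_n^\pm=\lambda_n^{\pm1}d_n^\pm,\qquad
\LL(\bar a_n)\,e_n^0=d_n^0,\qquad \lambda_n\to\infty,
\]
where $(e_n^+,e_n^0,e_n^-)$ and $(d_n^+,d_n^0,d_n^-)$ converge to bases $(e^+,e^0,e^-)$ and $(d^+,d^0,d^-)$. In each of these bases the middle vector is unit spacelike, and the other two are null and orthogonal to it.

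For $\zeta=(r,s,t)\in\R^3$, put
\begin{align*}
P_n(\zeta)&=y_n+\lambda_n^{-1}r\,e_n^++s\,e_n^0+t\,e_n^-,\\
P_n'(\zeta)&=y_n'+r\,d_n^++s\,d_n^0+\lambda_n^{-1}t\,d_n^-.
\end{align*}
Then $\bar a_nP_n(\zeta)=P_n'(\zeta)$, and the affine maps $P_n$ and $P'_n$ converge. By \eqref{eq:bundle}, $a_n$ carries $(P_n(\zeta),z)$ to $(P_n'(\zeta),z')$ if and only if
\begin{equation}\label{eq:graph}
p_nz+q_nz'+\psi_n(\zeta)=m_n,
\end{equation}
where $p_n,q_n\ne0$, the function $\psi_n$ is linear, and $m_n\in\R$. Scale this equation so that $|p_n|+|q_n|+\|\psi_n\|=1$. We have no bound on $m_n$.

Pass to a subsequence with $(p_n,q_n,\psi_n)\to(p,q,\psi)\ne0$, and write
\[
\psi(r,s,t)=\psi^+r+\psi^0s+\psi^-t.
\]
Replacing $a_n$ by $a_n^{-1}$ exchanges $(p,\psi^-)$ with $(q,\psi^+)$. We may therefore assume that one of the following holds:
\begin{itemize}
\item[(i)] $(p,\psi^-)\ne(0,0)$;
\item[(ii)] $p=q=\psi^+=\psi^-=0$ and $\psi^0\ne0$.
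\end{itemize}

\smallskip\noindent\emph{Step 3: the conjugates.}
Choose $h\in\Delta$ with $\LL(\bar h)d^+\notin\R d^+$, and note that $\theta(h)=1$. Put $b_n=a_n^{-1}ha_n$.

The $d_n^-$-coefficient of $\LL(\bar h)d_n^+$ has a nonzero limit, since distinct null lines are not orthogonal. Hence the norm of $\LL(\bar b_n)e_n^+$ is at least a constant times $\lambda_n^2$. In particular $b_n$ takes infinitely many values. It suffices to show that $b_n$ returns in $\X$.

Consider the following four equations in the eight unknowns $(\zeta,\tilde\zeta,z,\tilde z)$:
\begin{align}
\bar hP_n'(\zeta)-P_n'(\tilde\zeta)&=0,\label{eq:base}\\
p_n(z-\tilde z)+\psi_n(\zeta)-\psi_n(\tilde\zeta)-q_nf_h\big(P_n'(\zeta)\big)&=0.\label{eq:fiber}
\end{align}
Given a solution, define $z'$ by \eqref{eq:graph}. Then $ha_n$ carries $(P_n(\zeta),z)$ to
\[
\Big(P_n'(\tilde\zeta),\ z'+f_h\big(P_n'(\zeta)\big)\Big).
\]
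By \eqref{eq:fiber} and \eqref{eq:graph}, this point is also the image of $(P_n(\tilde\zeta),\tilde z)$ under $a_n$. Thus
\[
b_n\big(P_n(\zeta),z\big)=\big(P_n(\tilde\zeta),\tilde z\big).
\]
So it suffices to find solutions which remain bounded as $n\to\infty$.

\smallskip\noindent\emph{Step 4: bounded solutions.}
The constant $m_n$ does not appear in \eqref{eq:base} or \eqref{eq:fiber}. Their left sides therefore define a convergent sequence of affine maps $\R^8\to\R^4$. If the linear part of the limit is surjective, then bounded solutions exist: restrict to a fixed $4$-dimensional subspace on which it is invertible.

The limiting linear part of \eqref{eq:base} is
\[
\LL(\bar h)(r\,d^++s\,d^0)-(\tilde r\,d^++\tilde s\,d^0).
\]
It maps onto $\R^{2,1}$, because the null planes $(d^+)^\perp$ and $\LL(\bar h)(d^+)^\perp$ are distinct. We must show that the limiting linear part of \eqref{eq:fiber} is nonzero on its kernel.

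In case (i), the kernel contains the coordinate directions $z$ and $t$. The limiting linear part of \eqref{eq:fiber} takes the values $p$ and $\psi^-$ on them, and one of these is nonzero.

In case (ii), this linear part is $\psi^0(s-\tilde s)$. Choose $w\ne0$ such that both
\[
w=r\,d^++s\,d^0\qquad\text{and}\qquad\LL(\bar h)w=\tilde r\,d^++\tilde s\,d^0
\]
lie in $(d^+)^\perp$. These coordinates give an element of the kernel. By Lemma~\ref{lem:sign}, $\tilde s=-s\ne0$. The value on this element is $2\psi^0s\ne0$.

In both cases $b_n$ returns, contradicting the properness of $\Gamma$.
\end{proof}

\subsection{The classification}\label{sec:conclusionfour}

\begin{proof}[Conclusion of the proof of Theorem~\ref{thm:four}]
The first assertions are Lemma~\ref{lem:line}, Lemma~\ref{lem:isometric} and Proposition~\ref{prop:descent}. Let $N$ be the kernel of $\Gamma\to\bG$. A nontrivial $\gamma\in N$ acts on each line $\{y\}\times\R$ without fixed points. So in \eqref{eq:bundle} we have $\theta(\gamma)=1$, and the affine function $f_\gamma$ has no zero, hence is constant. Thus $N$ is a discrete group of translations along $\ell$, and is trivial or infinite cyclic.

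If $N$ is trivial, then $\bG\cong\Gamma$ is torsionfree and so acts freely on $\E$. By Theorem~\ref{thm:three}(1), $\E/\bG$ is a Margulis spacetime, and $M$ is an affine line bundle over it. If $N\cong\Z$, then $\X/N\to\E$ is a $\bG$-equivariant circle bundle. Its quotient is the Seifert fibration in (2).
\end{proof}

Conversely, suppose that a group of maps of the form \eqref{eq:bundle} has proper image in $\Isom(\E)$, and that the kernel is a discrete group of translations. A returning sequence then lies in finitely many cosets of the kernel, and in a finite subset of each. So the group acts properly on $\X$.

In particular, let $\E/F$ be a Margulis spacetime. The manifolds of type (1) over it are obtained by assigning to each free generator of $F$ an arbitrary nonzero number $\theta$ and an arbitrary affine function $f$.

\section{Tameness and finite presentation}\label{sec:tame}

\subsection{Solvable fundamental groups}
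The following holds in every dimension. It may be known, but we include a proof for lack of a reference.

\begin{prop}\label{prop:solvable}
A complete affine manifold $M=\X/\Gamma$ with $\Gamma$ virtually solvable has a finite cover diffeomorphic to the interior of a compact manifold.
\end{prop}

\begin{proof}
After passing to a subgroup of finite index, $\Gamma$ is cocompact in a closed connected solvable subgroup $J\subset\Aff(\X)$, its \emph{syndetic hull} \cite{FG,GS}. Let $\widehat J$ be the identity component, in the classical topology, of the Zariski closure of $J$. Write $\widehat J=B\rtimes T$, where $T$ is a compact torus and $B$ is triangularizable over $\R$.

The groups $J$ and $\widehat J$ have the same derived Lie algebra, so $J$ is normal in $\widehat J$. Hence $K=JT$ is a closed connected group in which $\Gamma$ is cocompact. In particular $K$ acts properly on $\X$.

We have $K=(K\cap B)\rtimes T$. The connected triangular group $K\cap B$ is a product of finitely many one-parameter subgroups with real eigenvalues, and $T$ is semialgebraic. Therefore $K$ is definable in the real exponential field, which is o-minimal \cite{Wilkie}.

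Choose an origin and a Euclidean norm on $\X$, and define
\[
\phi(x)=\min_{k\in K}|kx|^2.
\]
For $x$ in a compact set, properness lets us take the minimum over a fixed compact subset of $K$. So $\phi$ is locally Lipschitz. It is also definable and $K$-invariant, and it descends to a proper function on $M$.

A definable locally Lipschitz function has only finitely many critical values in the sense of Clarke \cite{BDLS}. So each point of $M$ outside some compact set has a neighborhood on which $\phi$ increases at a definite rate in some fixed direction. A partition of unity combines these directions into a smooth vector field $\xi$ with the same property. Mollifying $\phi$ in charts, with sufficiently small error, gives a smooth proper function $\tilde\phi\ge0$ with $\xi\tilde\phi>0$ outside a compact set. Hence $M$ is diffeomorphic to the interior of a large sublevel set of $\tilde\phi$.
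\end{proof}

\subsection{Dimension four}

\begin{proof}[Proof of Corollary~\ref{cor:tame}]
By Proposition~\ref{prop:solvable}, we may assume that $\Gamma$ is not virtually solvable. Apply Theorem~\ref{thm:four}. By Selberg's lemma, after passing to a finite cover we may assume that $\bG$ is torsionfree, that $\LL(\bG)\subset\SO(2,1)^0$, and that $\theta>0$. By Theorem~\ref{thm:three}, $\mathcal H=\E/\bG$ is an open handlebody.

The manifold $M$ is then an oriented affine line bundle or a principal circle bundle over $\mathcal H$. Since $\mathcal H$ has the homotopy type of a graph, the bundle is smoothly trivial.
\end{proof}

\subsection{Dimensions five and six}

\begin{proof}[Proof of Corollary~\ref{cor:fp}]
Virtually polycyclic groups and finitely generated discrete subgroups of $\Isom(\mathsf H^2)$ are finitely presented, and finite presentability is preserved by extensions. So the case $n\le5$ follows from \S\ref{sec:linear} and Theorem~\ref{thm:five}.

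For $n\ge6$, let $F$ be a free group of rank two acting freely and properly on $\E$ \cite{Margulis}. Then $F\times F$ acts freely and properly on $\E\times\E\times\R^{n-6}$, and so does each of its subgroups. Consider the homomorphism $F\times F\to\Z$ sending all four generators to $1$. Its kernel is finitely generated but not finitely presented \cite{Bieri}.
\end{proof}

\end{document}
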